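\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\cE{\mathcal E}
\def\We{\mathrm{We}}
\def\Sp{\mathrm{Sp}}
\def\la{\langle}
\def\ra{\rangle}
\def\wh{\widehat}
\def\ov{\overline}
\def\phi{\varphi}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\sm{\smallskip}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Hardy's uncertainty principle for convex weights]
{Hardy's uncertainty principle for convex weights and the Hilbert transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact threshold for the existence of a nonzero function on $\R^n$ such that the function and its Fourier transform, or its Wigner function, decay at prescribed convex exponential rates. In Hardy's problem for two arbitrary norms, the critical constant is given by the norm of the Hilbert transform between disjoint sets. We also obtain an explicit answer to the problem of Gelfand and Shilov on the non-triviality of spaces of type $W$.
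\end{abstract}

\maketitle

\section{Introduction}

In quantum tomography a state is recorded through the integrals of its Wigner function over affine Lagrangian subspaces. The Wigner function may change sign, but each family of parallel Lagrangian subspaces yields a probability density. The densities of position and momentum are two examples. The uncertainty principle prevents these densities from decaying too rapidly at the same time.

The purpose of this paper is to determine exactly how rapidly they can decay, in any dimension, when decay is measured by convex functions.

An example shows the form of the answer. By Hardy's theorem \cite{Har}, a nonzero function on the line with $|f(x)|\le Ce^{-ax^2/2}$ and $|\wh f(\xi)|\le Ce^{-a\xi^2/2}$ exists only for $a\le1$. By Hilbert's inequality, the Hilbert transform has norm $1$ as an operator from $L^2$ of a half-line to $L^2$ of the complementary half-line. These two constants agree for a reason. If $|x|$ and $|\xi|$ are replaced by norms on $\R^n$, Gaussians need not be extremal, and neither polar duality nor symplectic capacity gives the right constant. The description by the Hilbert transform remains exact.

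The method is duality for plurisubharmonic functions. Its phase-space setting follows the paper of Marmo, Michor and Neretin \cite{MMN} on the Lagrangian Radon transform. There, functions on phase space are viewed as the tensor product of the Weil representation and its conjugate, and are then continued to a complex domain. We use the marginals and the tensor product as follows. Lagrangian marginals, together with complex continuation, turn a decaying state into a plurisubharmonic function on $\C^{2n}$. Conversely, a plurisubharmonic function yields an entire function on the complexified phase space, and the tensor product decomposition extracts a state from it.

\section{Introducing the problem}

\subsection*{Two questions}
A {\it weight} on $\R^m$ is a convex function $\phi:\R^m\to[0,\infty)$ such that $\phi(0)=0$ and $\phi(x)/|x|\to\infty$ as $|x|\to\infty$. Its Legendre transform $\phi^*$ is again a weight. Given weights $\phi$, $\psi$ on $\R^n$, we ask for which $\lambda>0$ there is a nonzero $f\in L^2(\R^n)$ with
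\begin{equation}\label{eq:two}
|f(x)|\le Ce^{-\phi(\lambda x)},\qquad |\wh f(\xi)|\le Ce^{-\psi(\lambda\xi)}.
\end{equation}
Given a weight $\Phi$ on $\R^{2n}$, we ask the same about the Wigner function:
\begin{equation}\label{eq:wig}
|W_f(z)|\le Ce^{-\Phi(\lambda z)}.
\end{equation}
The second question contains the first, and also its analogue for additional Lagrangian marginals (Proposition \ref{pr:marg}). Theorems \ref{th:main} and \ref{th:two} give the critical value of $\lambda$.

{\it No symmetry, smoothness or regularity of growth is assumed. We do not decide existence at the critical value itself, and we do not treat non-convex weights.}

\subsection*{Earlier work}
For $n=1$ the threshold was found by Hardy \cite{Har} for squares and by Morgan \cite{Mor} for powers; see \cite{HJ}, \cite{Naz} for further results on the line. Beurling's theorem gives $\lambda\le1$ for $\psi=\phi^*$, see \cite{Hor91}, \cite{BDJ}. Morgan's theorem shows that this bound is not sharp. In several variables, the sharp results for such weights that we know concern quadratic forms or reduce to one variable, see \cite{BDJ}, \cite{GZ}, \cite{dGL}.

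Convex exponents in (\ref{eq:wig}) were taken up by de Gosson and Luef \cite{dGL}. For uniformly convex exponents they gave a necessary condition in terms of symplectic capacity. The relation of Hardy's theorem to polar duality is discussed in \cite{dG}. Theorem \ref{th:norms} shows that these invariants do not determine the threshold, even up to a factor independent of $n$.

\subsection*{Spaces of type $W$}
For even weights $M$, $\Omega$ on $\R$, the space $W_M^\Omega$ of Gelfand and Shilov consists of the entire functions with $|f(x+is)|\le Ce^{-M(ax)+\Omega(bs)}$ for some $a,b,C>0$. Equivalently \cite{CCK}, (\ref{eq:two}) holds for $\phi=M$, $\psi=\Omega^*$ and some $\lambda>0$. The problem of deciding when their spaces are nonzero goes back to \cite{GS}; see \cite{DV} for a discussion and for spaces of functions analytic in strips. Theorem \ref{th:W} solves it for all spaces $W_M^\Omega$.

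\subsection*{Sources of the method}
Besides \cite{MMN}, we rely on several known ideas. Duality between weighted spaces of entire functions and Jensen measures appears in the work of Koosis \cite{Koo} and Khabibullin \cite{Kha}. Subharmonic minorants are a standard tool for sharp inequalities for the Hilbert transform, see \cite{Pic}, \cite{OY}. The integral conditions in Theorem \ref{th:W} are those that govern the Hilbert transform between Orlicz spaces \cite{Cia}.

\subsection*{Notation}
\begin{itemize}
\item $\wh f(\xi)=(2\pi)^{-n/2}\int f(x)e^{-ix\cdot\xi}dx$, and for $z=(x,\xi)$,
$$W_f(z)=(2\pi)^{-n}\int f(x+s/2)\,\ov{f(x-s/2)}\,e^{-is\cdot\xi}\,ds.$$
\item $\omega\bigl((u,v),(u',v')\bigr)=u\cdot v'-v\cdot u'$. Both $\omega$ and the dot product are extended bilinearly to complex vectors.
\item $\oint$ is the mean value over the circle $\T=\R/2\pi\mathbb Z$.
\item $H$ is the Hilbert transform on $\T$, given by $He^{ik\theta}=-i\operatorname{sgn}(k)e^{ik\theta}$ and applied coordinate-wise.
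\item $p^*$ is the norm dual to a norm $p$, and $1/r+1/r'=1$.
\end{itemize}

\section{Thresholds}

\subsection*{The Wigner function}
We call $\lambda>0$ {\it admissible} for a weight $\Phi$ on $\R^{2n}$ if there is a constant $C$ such that
\begin{equation}\label{eq:adm}
\frac{\lambda^2}4\oint\omega(\gamma,H\gamma)\le\oint\Phi^*(\gamma)+C
\end{equation}
for all bounded measurable $\gamma:\T\to\R^{2n}$. By bounded approximation almost everywhere, it suffices to test trigonometric polynomials, or step functions. Since $\Phi^*\ge0$, any positive number below an admissible one is admissible. Let $\Lambda(\Phi)\in[0,\infty]$ be the supremum of the admissible numbers.

\begin{theorem}\label{th:main}
If $0<\lambda<\Lambda(\Phi)$, then {\rm(\ref{eq:wig})} has a nonzero solution in the Schwartz space. If $\lambda>\Lambda(\Phi)$, it has no nonzero solution in $L^2(\R^n)$.
\end{theorem}

\subsection*{A function and its Fourier transform}
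We say that bounded measurable functions $u,v:\T\to\R^n$ are {\it disjoint} if $|u|\,|v|=0$. Let $\Lambda(\phi,\psi)\in[0,\infty]$ be the supremum of those $\lambda$ for which there is a constant $C$ with
\begin{equation}\label{eq:disj}
\lambda^2\oint u\cdot Hv\le\oint\phi^*(u)+\oint\psi^*(v)+C
\qquad\text{for all disjoint $u$, $v$.}
\end{equation}

\begin{theorem}\label{th:two}
The inequalities {\rm(\ref{eq:two})} have a nonzero solution if $0<\lambda<\Lambda(\phi,\psi)$, and have none if $\lambda>\Lambda(\phi,\psi)$.
\end{theorem}

\subsection*{The problems of Hardy and Morgan for norms}
Let $p$, $q$ be norms on $\R^n$ and let $1<r<\infty$. Denote by $h_r(p,q)$ the norm of
$$H:\ L^r\bigl(\T;(\R^n,q^*)\bigr)\to L^r\bigl(\T;(\R^n,p)\bigr).$$
The norm of $H$ between disjoint sets is
$$
\kappa_r(p,q)=\sup\Bigl\{\oint u\cdot Hv:\ u,v\text{ disjoint},\ \oint p^*(u)^{r'}\le1,\ \oint q^*(v)^r\le1\Bigr\}.
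$$
We abbreviate $\kappa(p)=\kappa_2(p,p^*)$.

\begin{theorem}\label{th:norms}
{\rm a)} For $\phi=p^r/r$ and $\psi=q^{r'}/r'$ we have $\Lambda(\phi,\psi)^2=1/\kappa_r(p,q)$. Moreover,
$$\tfrac12h_r(p,q)\le\kappa_r(p,q)\le h_r(p,q).$$
In particular, the critical value of $a$ in
\begin{equation}\label{eq:hardy}
|f(x)|\le Ce^{-a\,p(x)^2/2},\qquad|\wh f(\xi)|\le Ce^{-a\,p^*(\xi)^2/2}
\end{equation}
is $1/\kappa(p)$.

\sm

{\rm b)} If $p$ comes from an inner product, then $\kappa(p)=1$. For every other norm, $\kappa(p)>1$.

\sm

{\rm c)} For $p(x)=\max_j|x_j|$ and $n\ge2$,
$$\tfrac1\pi\log\tfrac n\pi\le\kappa(p)\le C\log n,$$
where $C$ is an absolute constant.
\end{theorem}

{\sc Remarks.} a) Polar duality gives the necessary condition $a\le1$ in (\ref{eq:hardy}). By part b), this bound is sharp only for ellipsoids.

\sm

b) A Gaussian satisfies (\ref{eq:hardy}) only if $ap^2\le Q\le a^{-1}p^2$ for some quadratic form $Q$. For the cube this forces $a\le n^{-1/2}$, whereas the true threshold has order $1/\log n$.

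\sm

c) On phase space, (\ref{eq:hardy}) corresponds to the product of the unit balls of $p$ and $p^*$. Its Hofer--Zehnder capacity equals $4$ for every $p$, see \cite{AKO}.

\sm

d) The operator $H$ is bounded on $L^2(\T;X)$ exactly when the Banach space $X$ has the UMD property \cite{HNVW}. Thus a single $a>0$ serves in (\ref{eq:hardy}) for all finite-dimensional subspaces of $X$ if and only if $X$ is a UMD space.
\hfill$\square$

\subsection*{The problem of Gelfand and Shilov}

\begin{theorem}\label{th:W}
Let $\phi$, $\psi$ be even weights on $\R$, regarded also as radial weights on $\R^n$. The inequalities {\rm(\ref{eq:two})} have a nonzero solution for some $\lambda>0$ if and only if there is $A>0$ such that for all $t\ge1$
\begin{equation}\label{eq:W}
\int_1^t\frac{\phi(s)}{s^2}\,ds\le\frac{\psi^*(At)}t,\qquad
\int_1^t\frac{\psi(s)}{s^2}\,ds\le\frac{\phi^*(At)}t.
\end{equation}
\end{theorem}

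\section{Weyl operators with complex parameters. Lagrangian marginals}

\subsection*{A property of weights}
Let $\Phi$ be a weight, $0<s<t$ and $a\ge0$. Then
\begin{equation}\label{eq:room}
\sup_{|w|\le1}\Phi\bigl(s(z+w)\bigr)+a|z|\le\Phi(tz)+C.
\end{equation}
Indeed, convexity gives $\Phi(s(z+w))\le\frac st\Phi(tz)+C$, and the remaining part $(1-\frac st)\Phi(tz)$ grows faster than $a|z|$.

\subsection*{Weyl operators}
For details on real parameters, see \cite{Fol}. For $\zeta=(u,v)\in\C^{2n}$ and an entire function $f$ on $\C^n$, put
$$E(\zeta)f(x)=e^{u\cdot x-\frac i2u\cdot v}f(x-iv).$$
Then
\begin{equation}\label{eq:comp}
E(\zeta)E(\zeta')=e^{\frac i2\omega(\zeta,\zeta')}E(\zeta+\zeta').
\end{equation}
For real $y$ the operators $E(iy)$ are the usual unitary Weyl operators on $L^2(\R^n)$. Up to a constant factor, the map
\begin{equation}\label{eq:tensor}
b\mapsto\int_{\R^{2n}}b(y)E(iy)\,dy
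\end{equation}
extends to a unitary operator from $L^2(\R^{2n})$ onto the space $L^2(\R^n)\otimes\ov{L^2(\R^n)}$ of Hilbert--Schmidt operators. After a Fourier transform in $b$, this is the tensor product decomposition of \cite[Section 9]{MMN}.

Let $g_0(x)=\pi^{-n/4}e^{-x\cdot x/2}$. By {\it coherent vectors} we mean nonzero multiples of the functions $E(\zeta)g_0$. They span a dense subspace of $L^2$. We have $\la E(\zeta)g_0,g_0\ra=e^{\zeta\cdot\zeta/4}$, and by (\ref{eq:comp}),
\begin{equation}\label{eq:gauss}
\|E(\zeta)E(iy)g_0\|=e^{-\omega(\Re\zeta,y)}\|E(\zeta)g_0\|.
\end{equation}

Denote by $\cE$ the space of $f\in L^2$ such that $c_f(y)=\la f,E(iy)g_0\ra$ decays faster than every exponential. The next lemma is standard.

\begin{lemma}\label{l:entire}
{\rm a)} If $e^{a|x|}f$ and $e^{a|\xi|}\wh f$ belong to $L^2$ for all $a$, then $f\in\cE$.

{\rm b)} Every $f\in\cE$ is entire. The map $\zeta\mapsto E(\zeta)f$ is an entire $L^2$-valued function, and its values are Schwartz functions. For $f,h\in\cE$ we have $\la E(\zeta)f,h\ra=\la f,E(\ov\zeta)h\ra$.
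\end{lemma}

{\sc Proof.} a) For $y=(u,v)$, the function $E(iy)g_0$ has modulus $g_0(x+v)$, and its Fourier transform has modulus $g_0(\xi-u)$. Hence $|c_f(y)|$ is bounded both by $C_ae^{-a|v|}$ and by $C_ae^{-a|u|}$.

b) The inversion formula $f=(2\pi)^{-n}\int c_f(y)E(iy)g_0\,dy$ converges locally uniformly on $\C^n$. Apply $E(\zeta)$ under the integral. By (\ref{eq:gauss}), the result converges in $L^2$, locally uniformly in $\zeta$. The map $y\mapsto E(iy)E(\zeta)f$ is smooth in $L^2$, so $E(\zeta)f$ is a Schwartz function. The last identity holds for imaginary $\zeta$, and both of its sides are entire.
\hfill$\square$

\subsection*{The Laplace transform of a Wigner function}
For a nonzero $f\in\cE$ and $\eta\in\R^{2n}$, put
$$\Psi_f(\eta)=\log\|E(\eta/2)f\|^2.$$

\begin{lemma}\label{l:laplace}
For all $\eta,z\in\R^{2n}$,
\begin{align}
e^{\Psi_f(\eta)}&=\int e^{\eta\cdot z}W_f(z)\,dz,\label{eq:lap}\\
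|W_f(z)|&\le\pi^{-n}e^{\Psi_f(\eta)-\eta\cdot z}.\label{eq:point}
\end{align}
The function $\eta+iy\mapsto\Psi_f(\eta)-\frac14\omega(\eta,y)$ is plurisubharmonic on $\C^{2n}$.
\end{lemma}

{\sc Proof.} For $z=(x,\xi)$ consider the unitary operator
$$R_zf(t)=e^{2i\xi\cdot(t-x)}f(2x-t).$$
Direct calculation gives $W_f(z)=\pi^{-n}\la R_zf,f\ra$ and $E(iy)R_zE(iy)=e^{2iy\cdot z}R_z$. Thus
$$\la R_zE(\zeta)f,E(\ov\zeta)f\ra=e^{2\zeta\cdot z}\la R_zf,f\ra$$
for imaginary $\zeta$, and by analyticity for all $\zeta$. Taking $\zeta=\eta/2$, we see that $e^{\eta\cdot z}W_f(z)$ is the Wigner function of $h=E(\eta/2)f$. Now (\ref{eq:lap}) and (\ref{eq:point}) follow from $\int W_h=\|h\|^2$ and $|W_h|\le\pi^{-n}\|h\|^2$.

By (\ref{eq:comp}), for $\zeta=\eta+iy$ we have
$$\log\|E(\zeta/2)f\|^2=\Psi_f(\eta)-\tfrac14\omega(\eta,y).$$
The logarithm of the norm of a holomorphic vector function is plurisubharmonic.
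\hfill$\square$

\sm

{\sc Remark.} The last assertion is the Robertson--Schr\"odinger uncertainty relation for the states $E(\eta/2)f$.
\hfill$\square$

\subsection*{Lagrangian marginals}
Let $\We$ be the Weil representation of $\Sp(2n,\R)$, so that $W_{\We(g)f}=W_f\circ g^{-1}$. If $W_f$ is integrable, its Lagrangian Radon transform is given almost everywhere by
\begin{equation}\label{eq:radon}
\int_{\R^n}W_f\bigl(g^{-1}(x,\xi)\bigr)\,d\xi=|\We(g)f(x)|^2.
\end{equation}
Fix $g_1,\dots,g_m\in\Sp(2n,\R)$, where $g_1$ is the identity and $g_2(x,\xi)=(\xi,-x)$. Put $f_j=\We(g_j)f$, so that $|f_1|=|f|$ and $|f_2|=|\wh f|$. Let $\ell_j(z)\in\R^n$ be the $x$-component of $g_jz$. Given weights $\phi_j$ on $\R^n$, define the weight
$$\Phi(z)=2\max_j\phi_j(\ell_jz).$$

\begin{proposition}\label{pr:marg}
Let $f\in L^2$ and $0<\mu<\lambda$.

{\rm a)} If $|W_f(z)|\le Ce^{-\Phi(\lambda z)}$, then $|f_j(x)|\le C'e^{-\phi_j(\mu x)}$ for all $j$.

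{\rm b)} If $|f_j(x)|\le Ce^{-\phi_j(\lambda x)}$ for all $j$, then $|W_f(z)|\le C'e^{-\Phi(\mu z)}$.
\end{proposition}

{\sc Proof.} a) By (\ref{eq:room}), $|W_f(z)|\le Ce^{-2\phi_j(\mu\ell_jz)}e^{-|z|}$. Insert this in (\ref{eq:radon}).

b) Let $f\ne0$. By Lemma \ref{l:entire}, $f\in\cE$. Put $\chi(x)=2\phi_j(\mu x)$ and $\eta=\ell_j^tu$, where $u\in\R^n$. From (\ref{eq:lap}), (\ref{eq:radon}) and (\ref{eq:room}) we get
$$e^{\Psi_f(\eta)}=\int e^{u\cdot x}|f_j(x)|^2dx\le C\int e^{u\cdot x-\chi(x)-|x|}dx\le Ce^{\chi^*(u)}.$$
Hence (\ref{eq:point}) gives $|W_f(z)|\le Ce^{\chi^*(u)-u\cdot\ell_jz}$. Minimize over $u$ and then over $j$.
\hfill$\square$

\sm

Thus the threshold for prescribed decay of $f_1,\dots,f_m$ equals the threshold in (\ref{eq:wig}) for this weight $\Phi$.

\section{Analytic disks. Proof of Theorem \ref{th:main}}

By a {\it disk} in $\C^N$ we mean a map $\sigma$ holomorphic near $\{|w|\le1\}$. If $\sigma(0)=\eta+iy$, its boundary values have the form $\gamma+i(y+H\gamma)$ with $\gamma$ real and $\oint\gamma=\eta$. Every real trigonometric polynomial $\gamma$ arises in this way.

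\subsection*{Non-existence}
Let $f\ne0$ satisfy (\ref{eq:wig}). It suffices to show that every $\mu<\lambda$ is admissible. Fix $\nu$ with $\mu<\nu<\lambda$.

By (\ref{eq:radon}) and Lemma \ref{l:entire}, $f\in\cE$. Formulas (\ref{eq:lap}) and (\ref{eq:room}) give
$$\Psi_f(\eta)\le\Phi^*(\eta/\nu)+C.$$
Applying (\ref{eq:point}) at a point where $W_f\ne0$, we also get $\Psi_f(\eta)\ge-a|\eta|-C$ for some $a\ge 0$.

Let $\gamma$ be a trigonometric polynomial. Apply the sub-mean inequality to the plurisubharmonic function of Lemma \ref{l:laplace} on the disk with boundary values $\gamma+iH\gamma$. This gives
$$
\frac14\oint\omega(\gamma,H\gamma)\le\oint\Psi_f(\gamma)-\Psi_f\Bigl(\oint\gamma\Bigr)
\le\oint\bigl(\Phi^*(\gamma/\nu)+a|\gamma|\bigr)+C.
$$
By (\ref{eq:room}) for $\Phi^*$, the right-hand side is at most $\oint\Phi^*(\gamma/\mu)+C$. Replacing $\gamma$ by $\mu\gamma$, we obtain (\ref{eq:adm}) for $\mu$.

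\subsection*{Two theorems of complex analysis}
We use the following results.

\begin{itemize}
\item (Poletsky \cite{Pol}, Bu and Schachermayer \cite{BS}.) Let $V:\C^N\to\R$ be continuous. Its {\it disk envelope}
$$U(\zeta)=\inf\Bigl\{\oint V(\sigma(e^{i\theta})):\ \sigma\text{ is a disk},\ \sigma(0)=\zeta\Bigr\}\le V(\zeta)$$
is plurisubharmonic or identically $-\infty$.

\item (H\"ormander \cite[Theorem 4.4.4]{Hor}.) Let $U$ be plurisubharmonic on $\C^N$, with $e^{-U}$ integrable near $0$. Then there is an entire function $G_0$ such that $G_0(0)=1$ and $|G_0|^2e^{-U}(1+|\zeta|^2)^{-3N}$ is integrable on $\C^N$.
\end{itemize}

\subsection*{An entire function on the complexified phase space}

\begin{lemma}\label{l:G}
If $0<\lambda<\Lambda(\Phi)$, there is an entire function $G$ on $\C^{2n}$ such that $G(0)=1$ and
\begin{equation}\label{eq:G}
|G(\eta+iy)|\,e^{\omega(\eta,y)/8}\le C(1+|y|)^{-2n-1}e^{\Phi^*(\eta/\lambda)/2}.
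\end{equation}
\end{lemma}

{\sc Proof.} Choose an admissible $\mu>\lambda$, and let $U$ be the disk envelope of
$$V(\eta+iy)=\Phi^*(\eta/\mu)-\tfrac14\omega(\eta,y).$$
For a disk with boundary values $\gamma+i(y+H\gamma)$ and center $\eta+iy$, the mean of $V$ over the boundary is
$$\oint\Phi^*(\gamma/\mu)-\frac14\oint\omega(\gamma,H\gamma)-\frac14\omega(\eta,y)\ge-C-\frac14\omega(\eta,y).$$
Here we applied (\ref{eq:adm}) to $\gamma/\mu$. So $U$ is plurisubharmonic and locally bounded. Let $G_0$ be given by H\"ormander's theorem. Since $U\le V$, the function $|G_0|^2e^{-V}(1+|\zeta|^2)^{-6n}$ is integrable.

On the ball with center $\zeta=\eta+iy$ and radius $(1+|\zeta|)^{-1}$, the oscillation of $\omega(\eta,y)$ is bounded by an absolute constant. The sub-mean inequality for $|G_0|^2$ on this ball gives
$$|G_0(\zeta)|^2\le C(1+|\zeta|)^{16n}\exp\Bigl\{\sup_{|w|\le1}\Phi^*\bigl((\eta+w)/\mu\bigr)-\tfrac14\omega(\eta,y)\Bigr\}.$$
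Take a smooth function $\beta$ supported in the unit ball of $\R^{2n}$ with $\int\beta=1$, and put $B(\zeta)=\int\beta(w)e^{\zeta\cdot w}dw$. Then $B(0)=1$, and $|B(\zeta)|\le C_k(1+|\zeta|)^{-k}e^{|\eta|}$ for every $k$. By (\ref{eq:room}) for $\Phi^*$, the product $G=BG_0$ satisfies (\ref{eq:G}).
\hfill$\square$

\subsection*{Existence}
Let $G$ be as in Lemma \ref{l:G}. The function $y\mapsto G(iy)$ is nonzero and lies in $L^1\cap L^2$. By the unitarity of (\ref{eq:tensor}), the operator $\int G(iy)E(-iy/2)\,dy$ is nonzero. So there is a coherent vector $g$ such that
$$f:=\int G(iy)E(-iy/2)g\,dy\ne0.$$
For $\eta\in\R^{2n}$ put
$$F_\eta=\int G(\eta+iy)\,e^{\omega(\eta,y)/8}E(-iy/2)g\,dy.$$
By (\ref{eq:G}),
\begin{equation}\label{eq:F}
\|F_\eta\|^2\le Ce^{\Phi^*(\eta/\lambda)}.
\end{equation}

\begin{lemma}
We have $f\in\cE$ and $E(\eta/2)f=F_\eta$.
\end{lemma}

{\sc Proof.} Let $h$ be a coherent vector, and put $k(\zeta)=\la E(-\zeta/2)g,h\ra$. This is $e^{\zeta\cdot\zeta/16}$ times the exponential of an affine function. By (\ref{eq:comp}),
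$$\la f,E(\eta/2)h\ra=\int_{\zeta=iy}G(\zeta)\,e^{-i\omega(\eta,\zeta)/8}\,k(\zeta-\eta)\,dy.$$
The integrand is entire in $\zeta$. When $\Re\zeta$ stays bounded, $G$ grows at most exponentially and $k$ has Gaussian decay. We may therefore move the contour to $\zeta=\eta+iy$. Since $\omega(\eta,\eta)=0$, the result is
\begin{equation}\label{eq:weak}
\la f,E(\eta/2)h\ra=\la F_\eta,h\ra.
\end{equation}
Take $h=E(-\eta/2)E(iy)g_0$. Then (\ref{eq:weak}) and (\ref{eq:gauss}) give
$$|c_f(y)|\le C_\eta e^{\omega(\eta,y)/2}$$
for every $\eta$. As $\omega$ is non-degenerate, $f\in\cE$. The left-hand side of (\ref{eq:weak}) now equals $\la E(\eta/2)f,h\ra$, and coherent vectors span a dense subspace.
\hfill$\square$

\sm

From (\ref{eq:F}) and (\ref{eq:point}) we obtain $|W_f(z)|\le Ce^{\Phi^*(\eta/\lambda)-\eta\cdot z}$ for all $\eta$. Minimizing over $\eta$ gives (\ref{eq:wig}). This proves Theorem \ref{th:main}.

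\section{Disjoint supports. Proof of Theorem \ref{th:two}}

\subsection*{Separation of supports}
We call $u$, $v$, $t$ step functions if they are constant on the arcs of a finite partition of $\T$.

\begin{lemma}\label{l:sep}
Let $u,v:\T\to\R^n$ and $t:\T\to(0,1)$ be step functions. There are indicator functions $\chi_k$, converging weakly to $t$, such that the disjoint functions
$$u_k=\frac{\chi_k}t\,u,\qquad v_k=\frac{1-\chi_k}{1-t}\,v$$
satisfy $\oint u_k\cdot Hv_k\to\oint u\cdot Hv$.
\end{lemma}

{\sc Proof.} For bounded real functions $a,b,\alpha,\beta$ on $\T$, as $k\to\infty$,
\begin{equation}\label{eq:scales}
\oint a\,\alpha(k\,\cdot)\,H\bigl[b\,\beta(k\,\cdot)\bigr]\to
\Bigl(\oint\alpha\Bigr)\Bigl(\oint\beta\Bigr)\oint aHb+\Bigl(\oint ab\Bigr)\oint\alpha H\beta.
\end{equation}
For trigonometric polynomials this follows from the identity
$$H[b\,\beta(k\,\cdot)]=\Bigl(\oint\beta\Bigr)Hb+b\,(H\beta)(k\,\cdot),$$
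which holds for large $k$. The general case follows by approximation in $L^4$, because $\|a\,\alpha(k\,\cdot)\|_2\le\|a\|_4\|\alpha\|_4$ uniformly in $k$.

Let $I_j$ be arcs on which $u$, $v$, $t$ are constant. Let $\alpha_j$ be an indicator function on $\T$ whose mean is the value of $t$ on $I_j$. Put $\chi_k(\theta)=\alpha_j(k\theta)$ for $\theta\in I_j$. Apply (\ref{eq:scales}) coordinate-wise with
$$a=1_{I_j}u/t,\quad b=1_{I_l}v/(1-t),\quad\alpha=\alpha_j,\quad\beta=1-\alpha_l.$$
The second term in (\ref{eq:scales}) vanishes. For $j\ne l$ we have $ab=0$, and for $j=l$ we have $\oint\alpha H(1-\alpha)=0$ because $H$ is skew-symmetric. Summing over $j$ and $l$ gives the claim.
\hfill$\square$

\subsection*{End of the proof}
Put
$$N(u,v)=\inf_{0<t<1}\Bigl\{t\,\phi^*\Bigl(\frac ut\Bigr)+(1-t)\,\psi^*\Bigl(\frac v{1-t}\Bigr)\Bigr\}.$$
The expression in braces is jointly convex in $(t,u,v)$, so $N$ is a finite convex function. Its Legendre transform is $\max\{\phi(x),\psi(\xi)\}$. Hence the weight $\Phi=2\max\{\phi,\psi\}$ satisfies $\Phi^*(2u,2v)=2N(u,v)$. For $\gamma=(2u,2v)$, condition (\ref{eq:adm}) becomes
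\begin{equation}\label{eq:N}
\lambda^2\oint u\cdot Hv\le\oint N(u,v)+C\qquad\text{for all bounded $u$, $v$.}
\end{equation}
Since $N(u,0)=\phi^*(u)$ and $N(0,v)=\psi^*(v)$, this implies (\ref{eq:disj}).

Conversely, assume (\ref{eq:disj}) and apply it to the functions $u_k$, $v_k$ of Lemma \ref{l:sep}. In the limit,
$$\lambda^2\oint u\cdot Hv\le\oint\Bigl\{t\,\phi^*\Bigl(\frac ut\Bigr)+(1-t)\,\psi^*\Bigl(\frac v{1-t}\Bigr)\Bigr\}+C.$$
Minimizing over $t$ on each arc gives (\ref{eq:N}) for step functions, and hence in general, with the same constant $C$.

Thus $\Lambda(\phi,\psi)=\Lambda(\Phi)$. Theorem \ref{th:two} now follows from Theorem \ref{th:main} and Proposition \ref{pr:marg} with $m=2$.

\section{Norms. Proof of Theorem \ref{th:norms}}

\subsection*{The critical constant}
Here $\phi^*=(p^*)^{r'}/r'$ and $\psi^*=(q^*)^r/r$. If $\lambda^2\kappa_r\le1$, Young's inequality gives (\ref{eq:disj}) with $C=0$. If $\lambda^2\kappa_r>1$, choose $u$, $v$ as in the definition of $\kappa_r$ with $\lambda^2\oint u\cdot Hv>1$. Then the pair $s^{1/r'}u$, $s^{1/r}v$ violates (\ref{eq:disj}) for large $s$. So $\Lambda^2=1/\kappa_r$.

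The inequality $\kappa_r\le h_r$ is H\"older's inequality. For the other bound, use Lemma \ref{l:sep} with $t=1/2$. In the limit, the norm of $u$ in $L^{r'}$ is multiplied by $2^{1/r}$, and the norm of $v$ in $L^r$ by $2^{1/r'}$. Hence $h_r\le2\kappa_r$. This proves a).

\subsection*{Rigidity}
For a Euclidean norm, $\kappa(p)=1$ by part a) and Hardy's theorem in $\R^n$, see \cite{BDJ}. We assume $\kappa(p)\le1$ and show that $p^2$ is a quadratic form.

Now (\ref{eq:disj}), and therefore (\ref{eq:N}), holds with $\lambda=1$ and $C=0$. Here $N(u,v)=\frac12(p^*(u)+p(v))^2$. For $a,b\in\R^n$,
$$\inf_u\bigl\{(p^*(u)+p(a))^2-2u\cdot b\bigr\}=p(a)^2-\bigl(p(b)-p(a)\bigr)_+^2=:V(a+ib).$$
Choosing $u$ optimally at each point in (\ref{eq:N}), we get $\oint V(v+iHv)\ge0$ for all smooth $v$. So the disk envelope $U$ of $V$ satisfies $U(0)=0$ and is plurisubharmonic on $\C^n$. Also $U(t\zeta)=t^2U(\zeta)$ for real $t\ne0$.

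\begin{lemma}\label{l:line}
For $a\in\R^n$ and $w\in\C$ we have $U(wa)=p(a)^2\Re w^2$.
\end{lemma}

{\sc Proof.} We may assume $p(a)=1$. The function $s\mapsto U(\sqrt s\,a)$ is well defined and subharmonic on $\C\setminus\{0\}$. It is not identically $-\infty$, and it is positively homogeneous of degree $1$. Such a function is convex. So it is the support function of a nonempty compact convex set $D\subset\C$.

We have $V(\sqrt s\,a)\le(\Re\sqrt s)^2=(|s|+\Re s)/2$. Thus $D$ lies in the disk $|d-\frac12|\le\frac12$. Since $V(ia)=-1$, the set $D$ also lies in the half-plane $\Re d\ge1$. Hence $D=\{1\}$.
\hfill$\square$

\sm

Put $m(\zeta)=\oint U(e^{i\theta}\zeta)$. This function is plurisubharmonic and nonnegative, and $m(w\zeta)=|w|^2m(\zeta)$ for $w\in\C$. For every holomorphic function $F$, the function $|e^{F(\zeta)}|^2m(\zeta)=m(e^{F(\zeta)}\zeta)$ is plurisubharmonic. It follows that $\log m$ is plurisubharmonic or identically $-\infty$. By Lemma \ref{l:line}, $m=0$ on $\R^n$. Since $\R^n$ is not pluripolar, $m\equiv0$.

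So for each $\zeta$, the subharmonic function $w\mapsto U(w\zeta)$ has zero mean on every circle centered at $0$. It is therefore harmonic. Being homogeneous of degree $2$, it satisfies $U(i\zeta)=-U(\zeta)$. Thus $-U$ is also plurisubharmonic, and $U$ is smooth. A smooth function homogeneous of degree $2$ is a quadratic form. By Lemma \ref{l:line}, $U=p^2$ on $\R^n$. This proves b).

\subsection*{The cube}
By a), it suffices to estimate the norm $h$ of $H$ on $L^2(\T;\ell_n^\infty)$.

Let $v_0(\theta)=1-\theta/\pi$ for $0<\theta<2\pi$. Then $|v_0|\le1$ and $Hv_0=\frac2\pi\log|2\sin(\theta/2)|$. Let $v$ have coordinates $v_0(\theta-2\pi j/n)$, $j=1,\dots,n$. At almost every point, some coordinate of $Hv$ has modulus at least $\frac2\pi\log\frac n\pi$. Hence $h\ge\frac2\pi\log\frac n\pi$.

The upper bound is well known. For $s=\max\{4,\log n\}$, the norms of $\ell_n^\infty$ and $\ell_n^s$ differ by a factor at most $e$. By the theorem of M.~Riesz, $H$ has norm $O(s)$ on $L^s(\T;\ell_n^s)$. The Calder\'on--Zygmund decomposition gives a weak type $(1,1)$ bound $O(s)$ for $\ell^s_n$-valued functions. Marcinkiewicz interpolation then gives the bound $O(s)$ on $L^2(\T;\ell_n^s)$. This proves c).

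\section{Spaces of type $W$. Proof of Theorem \ref{th:W}}

By Theorem \ref{th:two}, we must show that (\ref{eq:W}) holds exactly when (\ref{eq:disj}) holds for some $\lambda>0$. Below, $\phi'$ is the right derivative.

\subsection*{Necessity}
Assume (\ref{eq:disj}). Decreasing $\lambda$, we may suppose $c:=\lambda^2/2\pi\le1$. Fix a unit vector $e$ and $T\ge1/c$. Let $v=Te$ on $(-1/T,0)$, and $v=0$ elsewhere. Since $\cot(x/2)\ge1/x$ for $0<x\le2$, we have for $0<\theta<1$
$$\lambda^2\,e\cdot Hv(\theta)=cT\int_{-1/T}^0\cot\frac{\theta-\theta'}2\,d\theta'\ge\frac c{\theta+1/T}=:s(\theta).$$
Let $u=\phi'(s(\theta))\,e$ on $(0,1)$, and $u=0$ elsewhere. Then $\lambda^2u\cdot Hv-\phi^*(u)\ge\phi(s(\theta))$ on $(0,1)$. So (\ref{eq:disj}) gives
$$c\int_1^{cT}\frac{\phi(s)}{s^2}\,ds\le\int_0^1\phi(s(\theta))\,d\theta\le\frac{\psi^*(T)}T+2\pi C.$$
With $t=cT\ge1$, this reads
$$\int_1^t\frac{\phi(s)}{s^2}\,ds\le\frac{\psi^*(t/c)}t+C'.$$
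By convexity, $\psi^*(At)\ge\psi^*(t/c)+t\,\psi^*(A-1/c)$ for $A>1/c$. For large $A$ we obtain the first inequality in (\ref{eq:W}). The second follows by symmetry, since $\oint u\cdot Hv=\oint(-v)\cdot Hu$ and the weights are even.

\subsection*{Sufficiency}
Assume (\ref{eq:W}). For $w\ge0$ on $(0,1)$, put $Pw(\tau)=\frac1\tau\int_0^\tau w$. Splitting $w$ at height $s$ shows that the set $\{Pw>2s\}$ has measure at most $\frac1s\int_{\{w>s\}}w$. Using this for $s\ge1$, together with $\phi'(s)\le\phi(2s)/s$, we get
\begin{equation}\label{eq:P}
\int_0^1\phi(Pw/2)\le\phi(1)+\int_{\{w>1\}}w\int_1^w\frac{\phi(2s)}{s^2}\,ds
\le\phi(1)+\int_0^1\psi^*(2Aw).
\end{equation}

Denote by $u^\#$ the decreasing rearrangement of $|u|$ on $(0,1)$. For a scalar function $b$ on $\T$, Calder\'on's estimate \cite[Chapter 3]{BeSh} states that
$$(Hb)^\#(\tau)\le C_0\Bigl(Pb^\#(\tau)+\int_\tau^1b^\#(s)\,\frac{ds}s\Bigr).$$
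Applying it to each coordinate, and using the Hardy--Littlewood inequality and Fubini's theorem, we obtain
$$\oint u\cdot Hv\le nC_0\int_0^1\bigl(u^\#Pv^\#+v^\#Pu^\#\bigr).$$
Young's inequality and (\ref{eq:P}) with $w=v^\#/2A$ give
$$\frac1{4A}\int_0^1u^\#Pv^\#\le\oint\phi^*(u)+\oint\psi^*(v)+\phi(1).$$
The term $v^\#Pu^\#$ is treated in the same way, using the second inequality in (\ref{eq:W}). Thus (\ref{eq:disj}) holds with $\lambda^2=(8nAC_0)^{-1}$. This proves Theorem \ref{th:W}.

\begin{thebibliography}{99}

\bibitem{AKO} S. Artstein-Avidan, R. Karasev, Y. Ostrover, From symplectic measurements to the Mahler conjecture, Duke Math. J. 163 (2014).

\bibitem{BeSh} C. Bennett, R. Sharpley, Interpolation of Operators, Academic Press, 1988.

\bibitem{BDJ} A. Bonami, B. Demange, Ph. Jaming, Hermite functions and uncertainty principles for the Fourier and the windowed Fourier transforms, Rev. Mat. Iberoamericana 19 (2003).

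\bibitem{BS} S. Bu, W. Schachermayer, Approximation of Jensen measures by image measures under holomorphic functions and applications, Trans. Amer. Math. Soc. 331 (1992).

\bibitem{CCK} J. Chung, S.-Y. Chung, D. Kim, Equivalence of the Gelfand--Shilov spaces, J. Math. Anal. Appl. 203 (1996).

\bibitem{Cia} A. Cianchi, Strong and weak type inequalities for some classical operators in Orlicz spaces, J. London Math. Soc. 60 (1999).

\bibitem{DV} A. Debrouwere, J. Vindas, On the non-triviality of certain spaces of analytic functions. Hyperfunctions and ultrahyperfunctions of fast growth, RACSAM 112 (2018).

\bibitem{Fol} G. B. Folland, Harmonic Analysis in Phase Space, Princeton University Press, 1989.

\bibitem{GS} I. M. Gelfand, G. E. Shilov, Generalized Functions, Vol. 2, Chapter IV, and Vol. 3, Chapter I, Academic Press, 1968 and 1967.

\bibitem{dG} M. de Gosson, Quantum polar duality and the symplectic camel: a new geometric approach to quantization, Found. Phys. 51 (2021).

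\bibitem{dGL} M. de Gosson, F. Luef, The multi-dimensional Hardy uncertainty principle and its interpretation in terms of the Wigner distribution; relation with the notion of symplectic capacity, arXiv:0803.0910.

\bibitem{GZ} K. Gr\"ochenig, G. Zimmermann, Hardy's theorem and the short-time Fourier transform of Schwartz functions, J. London Math. Soc. 63 (2001).

\bibitem{Har} G. H. Hardy, A theorem concerning Fourier transforms, J. London Math. Soc. 8 (1933).

\bibitem{HJ} V. Havin, B. J\"oricke, The Uncertainty Principle in Harmonic Analysis, Springer, 1994.

\bibitem{Hor} L. H\"ormander, An Introduction to Complex Analysis in Several Variables, 3rd ed., North-Holland, 1990.

\bibitem{Hor91} L. H\"ormander, A uniqueness theorem of Beurling for Fourier transform pairs, Ark. Mat. 29 (1991).

\bibitem{HNVW} T. Hyt\"onen, J. van Neerven, M. Veraar, L. Weis, Analysis in Banach Spaces, Vol. I, Springer, 2016.

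\bibitem{Kha} B. N. Khabibullin, Dual representation of superlinear functionals and its applications in function theory, II, Izv. Math. 65 (2001).

\bibitem{Koo} P. Koosis, La plus petite majorante surharmonique et son rapport avec l'existence des fonctions enti\`eres de type exponentiel jouant le r\^ole de multiplicateurs, Ann. Inst. Fourier 33 (1983).

\bibitem{MMN} G. Marmo, P. W. Michor, Yu. A. Neretin, The Lagrangian Radon transform and the Weil representation, J. Fourier Anal. Appl. 20 (2014).

\bibitem{Mor} G. W. Morgan, A note on Fourier transforms, J. London Math. Soc. 9 (1934).

\bibitem{Naz} F. L. Nazarov, Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type, Algebra i Analiz 5 (1993).

\bibitem{OY} A. Os\k{e}kowski, I. Yaroslavtsev, The Hilbert transform and orthogonal martingales in Banach spaces, Int. Math. Res. Not. (2021).

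\bibitem{Pic} S. K. Pichorides, On the best values of the constants in the theorems of M. Riesz, Zygmund and Kolmogorov, Studia Math. 44 (1972).

\bibitem{Pol} E. A. Poletsky, Plurisubharmonic functions as solutions of variational problems, Proc. Sympos. Pure Math. 52, Part 1 (1991).

\end{thebibliography}

\end{document}
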